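\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\Eb}{\overline E}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf\underline{#1}}\quad}
\newcommand{\done}{\hfill$\Box$\vskip 3mm}
\newcommand{\sect}[2]{\section*{\S#1. #2}\setcounter{section}{#1}\setcounter{equation}{0}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\bf Finite Volume Ends of K\"ahler Manifolds\\[2mm] with Negative Ricci Curvature}
\vskip 12mm
{\large\bf Abstract}
\end{center}

We study Yau's compactification problem one end at a time. Let $M$ be a complete K\"ahler manifold of negative Ricci curvature, possibly of infinite volume. We prove that an end of finite volume on which the Ricci curvature is bounded below is, outside an analytic set of codimension at least two, the complement of a normal crossing divisor in a compact K\"ahler manifold with boundary. No exceptional set is needed if $M$ is a surface or if the end has finite topological type. We assume no bound on the sectional curvature and no pseudoconcavity.

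\sect{1}{Introduction}

A classical theorem says that an end of finite area of a hyperbolic Riemann surface is compactified by adding finitely many points, whatever the rest of the surface may be. In higher dimensions, Siu and Yau \cite{SY} compactified complete K\"ahler manifolds of finite volume and pinched negative sectional curvature, and Yau \cite{Y1} asked whether finite volume and bounded curvature are enough. For negative Ricci curvature the basic result is the following (see also Nadel--Tsuji \cite{NT} and Yeung \cite{Ye}).

\head{Theorem}(Mok--Zhong \cite{MZ})\quad A complete K\"ahler manifold of finite volume, finite topological type, bounded sectional curvature and negative Ricci curvature is biholomorphic to a quasi--projective variety.
\vskip 3mm

Unlike the statement for Riemann surfaces, this theorem is global. It says nothing about a cusp as soon as some other end has infinite volume. Let us call an {\it end} of a manifold $M$ a connected open set $E$ whose closure $\Eb$ is a noncompact manifold with smooth, compact, nonempty boundary. (Thus $E$ may a priori contain infinitely many topological ends.) The local form of Yau's question is then as follows.

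\head{Problem}Let $E$ be an end of finite volume of a complete K\"ahler--Einstein manifold of negative Ricci curvature. Can $E$ be compactified by adding a compact analytic set?
\vskip 3mm

The results on single ends that we know of rest on strong pseudoconcavity or on an explicit model. Rossi \cite{Ro} filled in strongly pseudoconcave ends of dimension at least three. Marinescu and Dinh \cite{MD} filled in hyperconcave ends of dimension at least two, and proved that the added set is analytic when the end is covered by Zariski open sets with Stein coverings. Cusps of ball quotients are treated in Mok \cite{Mo}. All these ends carry strictly plurisubharmonic functions, which is already false for the product of a cusp with a compact curve. In the opposite direction, Datar--Fu--Song \cite{DFS}, Fu--Hein--Jiang \cite{FHJ} and Chen--Sha \cite{CS} start from an end that is already compactified and study the K\"ahler--Einstein metrics on it. Their cusps over non--flat Calabi--Yau manifolds have unbounded sectional curvature, so a general answer should involve only the Ricci curvature. We prove the following.

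\head{Main Theorem}Let $(M,\omega)$ be a connected K\"ahler manifold of complex dimension $n$ with $Ric<0$, and suppose that $M$ carries some complete K\"ahler metric (for instance $\omega$ itself). Let $E$ be an end of $M$ such that $\omega$ is complete on $\Eb$ and, for some constant $A$,
$$
Ric\geq -A\omega\quad\hbox{on }E,\qquad\qquad \int_E\omega^n<+\infty .
$$
\begin{enumerate}
\item[(a)] There is a closed analytic subset $B$ of $M$, contained in $E$ and of codimension at least two, such that $\Eb\setminus B$ is biholomorphic to $Z\setminus D$. Here $Z$ is a compact K\"ahler manifold with boundary $\partial E$, and $D$ is a compact divisor with simple normal crossings in the interior of $Z$.
\item[(b)] One can take $B=\emptyset$ if and only if the Betti numbers $b_{2k}(E)$ are finite for $2\leq k\leq n-1$.
\end{enumerate}

The condition in (b) is empty for $n=2$. So the Problem has an affirmative answer for all surfaces, and in every dimension for ends of finite topological type. For $n\geq3$ we do not decide whether the condition in (b) is automatic. Part (a) does show that $\pi_1(E)=\pi_1(E\setminus B)$ is always finitely presented.

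\head{Corollary}Conclusions (a) and (b) hold in each of the following cases.
\begin{enumerate}
\item[(i)] $E$ is an end of finite K\"ahler--Einstein volume of $\Omega/\Gamma$, where $\Omega\subset\CC^n$ is a bounded pseudoconvex domain and $\Gamma$ is any discrete group of automorphisms acting freely.
\item[(ii)] $E$ is the complement of a closed collar in a connected, complete, noncompact K\"ahler manifold with smooth compact weakly pseudoconvex boundary, finite volume, and $-A\omega\leq Ric<0$.
\end{enumerate}

The lower bound on the Ricci curvature cannot be dropped. If $\omega_j$ is the Poincar\'e metric of $\CC\setminus\{0,1/j\}$ and $\varepsilon_j>0$ decreases fast enough, then $\sum\varepsilon_j\omega_j$ is a complete metric of negative curvature and finite area on $\CC\setminus\{0,1,\frac12,\frac13,\dots\}$.

The global compactification theorems use B\'ezout estimates to bound the dimensions of spaces of sections, and then Siegel's argument to find a projective model. Our B\'ezout estimate is proved by integration by parts against cut--off functions, as in Mok--Zhong \cite{MZ} and Chen--Zhu \cite{CZ}, with an additional boundary term. But on a single end the spaces of sections are in general infinite dimensional, and there is no projective variety to map onto. We use the estimate instead to show that the image of $E$ in projective space defines a closed rectifiable current away from the image of $\partial E$. King's theorem \cite{Ki} then produces a compact model with boundary. To see that the added set is analytic, we replace the Gauss--Bonnet integrals of \cite{MZ}, which need the sectional curvature, by the Lelong numbers of a current made from the volume form. The idea that completeness forces the volume form to blow up goes back to Mok and Yau \cite{MY}.

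The paper is arranged as follows. Section 2 contains the construction of pluricanonical forms and the B\'ezout estimate. The compact model is built in Section 3, and the added set is shown to be analytic in Section 4. In Section 5 we remove the base locus and prove the Main Theorem and the Corollary.

\sect{2}{Pluricanonical forms and the B\'ezout estimate}

From now on $M$ and $E$ are as in the Main Theorem. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\theta=-Ric$. Thus $\theta$ is the curvature form of the canonical bundle $K$, and $0<\theta\leq A\omega$ on $\Eb$. The letters $C$ and $c$ denote positive constants. By completeness there are smooth functions $0\leq\chi_R\leq1$ with compact support in $\Eb$ such that $|d\chi_R|\leq C/R$, and $\chi_R=1$ on any given compact set when $R$ is large.

For $m\geq1$ set
$$
{\cal R}_m=\Big\{s\in H^0(M,K^m)\ :\ \int_E|s|^{2/m}\omega^n<+\infty\Big\}.
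$$
By H\"older's inequality ${\cal R}_m{\cal R}_l\subset{\cal R}_{m+l}$, and ${\cal R}_m$ contains the $L^2$ holomorphic sections. The measure $|s|^{2/m}\omega^n$ does not depend on the metric.

A {\it system} is a finite family $\Sigma=(s_0,\dots,s_N)$ in some ${\cal R}_m$, not all zero. It defines a meromorphic map $\Phi=[s_0:\dots:s_N]$ to $\PP^N$. We put
$$
\rho=\sum|s_i|^2,\qquad \beta=\Phi^*\omega_{FS}=m\theta+dd^c\log\rho\quad\hbox{on }\{\rho>0\}.
$$
If $\Sigma\subset{\cal R}_m$ and $\Sigma'\subset{\cal R}_l$, their {\it join} $\Sigma\vee\Sigma'\subset{\cal R}_{ml}$ consists of the monomials of degree $l$ in $\Sigma$ and the monomials of degree $m$ in $\Sigma'$. Away from their respective base points, the maps of $\Sigma$ and of $\Sigma'$ factor through the map of the join.

\head{Lemma 2.1}For every compact subset of $M$ there is a system whose map is a holomorphic embedding of a neighborhood of that subset.

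\head{Proof.}We use the $L^2$ estimate of Andreotti--Vesentini and H\"ormander in the form given by Demailly \cite{D1}. Suppose that $M$ carries a complete K\"ahler metric and that a line bundle has a possibly singular metric with curvature at least $\varepsilon\omega$, where $\varepsilon>0$ is continuous. Then for each $\bar\partial$--closed $(n,1)$--form $g$ with values in the bundle and $\int|g|^2/\varepsilon<\infty$, the equation $\bar\partial u=g$ has a solution with $\int|u|^2\leq\int|g|^2/\varepsilon$.

Given finitely many points, take a compactly supported weight, smooth elsewhere, which equals $(n+1)\log|z|^2$ in coordinates centered at each of them. Since $\theta>0$, the estimate applies to $K^{m-1}$ with this weight when $m$ is large. It gives $L^2$ holomorphic sections of $K^m$ with arbitrary $1$--jets at these points. By compactness, a join of finitely many of the resulting systems is free of base points and immersive on the given compact set. It then separates all pairs of distinct points close to the diagonal, and finitely many further joins separate the remaining pairs.\done

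This is the only place where the hypotheses on $M\setminus E$ are used. We next prove the B\'ezout estimate.

\head{Proposition 2.2}Let $u:\Eb\to[-\infty,+\infty)$ be continuous, finite on $\partial E$, and smooth where it is finite. Suppose that $\max(u,0)\in L^p(E)$ for all $p<\infty$, and that $\alpha=b\theta+dd^cu\geq0$ on $\{u>-\infty\}$ for some $b>0$. Then
$$
\int_{\{u>-\infty\}}\alpha^k\wedge\omega^{n-k}<+\infty,\qquad 0\leq k\leq n .
$$

\head{Proof.}Suppose first that $u\geq1$. We show by induction on $k$ that $\int_Eu^p\alpha^k\wedge\omega^{n-k}$ is finite for all $p\geq0$. For $k=0$ this is the hypothesis. Let $k\geq1$, $T=\alpha^{k-1}\wedge\omega^{n-k}$ and $\chi=\chi_R$. Stokes' formula gives
\begin{equation}\label{stokes}
\begin{split}
\int_E\chi^2u^p\alpha\wedge T={}&b\int_E\chi^2u^p\theta\wedge T+\int_{\partial E}u^pd^cu\wedge T\\
&-p\int_E\chi^2u^{p-1}du\wedge d^cu\wedge T-2\int_E\chi u^pd\chi\wedge d^cu\wedge T.
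\end{split}
\end{equation}
For $p\geq1$ and $R$ large, the Cauchy--Schwarz inequality yields
$$
\int_E\chi^2u^p\alpha\wedge T+\frac12\int_E\chi^2u^{p-1}du\wedge d^cu\wedge T
\leq C\int_Eu^{p+1}\omega\wedge T+\int_{\partial E}u^pd^cu\wedge T .
$$
The right side is finite and independent of $R$, which completes the induction. The case $p=1$ also shows that $\int_Edu\wedge d^cu\wedge T$ is finite. Hence for $p=0$ the last term of (\ref{stokes}) is $O(1/R)$, and we obtain
$$
\int_E\alpha\wedge T\leq bA\int_E\omega\wedge T+\int_{\partial E}d^cu\wedge T .
$$
So the integrals in the statement are bounded in terms of $b$, $A$, the volume of $E$, and the germ of $du$ along $\partial E$.

In general, fix a smooth convex function $\gamma$ with $\gamma(t)=1$ for $t\leq0$ and $\gamma(t)=t$ for $t\geq2$. The function $u_j=\gamma(u+j)\geq1$ is smooth on $\Eb$. Since $0\leq\gamma'\leq1$, we have $b\theta+dd^cu_j\geq0$. Moreover $du_j=du$ on $\{u>2-j\}$, and this set contains $\partial E$ for large $j$. The bounds for $u_j$ are therefore uniform, and we let $j\to\infty$.\done

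Fix a closed collar ${\cal K}$ of $\partial E$ in $\Eb$, and put $E_0=E$ and $E_1=\Eb\setminus{\cal K}$. A system is {\it admissible} if $\Phi$ is a holomorphic embedding, free of base points, on a neighborhood of ${\cal K}$. Admissible systems exist by the proof of Lemma 2.1, and the join of an admissible system with any system is admissible. Since $\rho^{1/m}\in L^1(E)$, Proposition 2.2 applies to $u=\log\rho$ and gives
\begin{equation}\label{bez}
\int_{E\cap\{\rho>0\}}\beta^k\wedge\omega^{n-k}<+\infty,\qquad 0\leq k\leq n,
\end{equation}
for every admissible system.

For $I=(i_0<\dots<i_n)$ consider the Wronskian
$$
W_I=s_{i_0}^{n+1}\,d(s_{i_1}/s_{i_0})\wedge\dots\wedge d(s_{i_n}/s_{i_0}).
$$
It is a holomorphic section of $K^{m'}$, where $m'=(n+1)m+1$. The function ${\cal W}=\sum_I|W_I|^2$ satisfies
\begin{equation}\label{wr}
{\cal W}\,\omega^n=c\,\rho^{n+1}\beta^n .
\end{equation}
Thus $|W_I|^{2/m'}\leq C(\rho^{1/m})^{1-1/m'}(\beta^n/\omega^n)^{1/m'}$. By (\ref{bez}) and H\"older's inequality, $W_I\in{\cal R}_{m'}$. We set
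$$
V=V(\Sigma)=\{x\in\Eb:{\cal W}(x)=0\}.
$$
This is the set of base points of $\Sigma$ and of points where $\Phi$ is not immersive. It is a nowhere dense analytic set, closed in $M$ and disjoint from ${\cal K}$. Note that $V(\Sigma\vee\Sigma')\subset V(\Sigma)$.

\sect{3}{A compact model of the end}

We recall the following theorem.

\head{Theorem 3.1}(King \cite{Ki})\quad On a complex manifold, a closed positive current of bidimension $(n,n)$ which is locally rectifiable with integer multiplicities is a locally finite sum $\sum\mu_i[Y_i]$. Here the $Y_i$ are irreducible analytic sets of dimension $n$ and the $\mu_i$ are positive integers.\done

Let $\Sigma$ be admissible. The compact sets $\Gamma_j=\Phi(\partial E_j)$, $j=0,1$, are disjoint.

\head{Lemma 3.2}The set $Y_j=\overline{\Phi(E_j\setminus V)}\setminus\Gamma_j$ is analytic of pure dimension $n$ in $\PP^N\setminus\Gamma_j$. On each irreducible component of $Y_j$, the number of preimages in $E_j\setminus V$ is almost everywhere equal to a positive integer.

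\head{Proof.}By (\ref{bez}) the positive current $T=\Phi_*[E_j\setminus V]$ has finite mass. It is rectifiable, and its multiplicity is the number of preimages. Let $\eta$ be a test form of degree $2n-1$ supported off $\Gamma_j$. Stokes' formula on the graph of $\Phi$, which is an analytic set, gives
$$
\int_{E_j\setminus V}\chi_R\,\Phi^*d\eta=-\int_{E_j\setminus V}d\chi_R\wedge\Phi^*\eta .
$$
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\beta$ with respect to $\omega$. Then
$$
|d\chi_R\wedge\Phi^*\eta|\leq\frac CR\sum_i\lambda_i^{1/2}\prod_{l\neq i}\lambda_l\ \omega^n
\leq\frac CR\,(\beta^{n-1}\wedge\omega+\beta^n).
$$
Letting $R\to\infty$ and using (\ref{bez}), we see that $T$ is closed off $\Gamma_j$. Its support there is $Y_j$, and Theorem 3.1 applies.\done

The part of $E$ near infinity may well accumulate on $\Gamma_0$. To separate the branches we use the classical space of germs. Let ${\cal G}$ be the set of all irreducible $n$--dimensional analytic germs at points of $\PP^N$, and let $\pi:{\cal G}\to\PP^N$ be the projection. If $Y$ is analytic of pure dimension $n$ in an open set $O\subset\PP^N$, the points of its normalization $Y^\nu$ are the irreducible germs of $Y$. Taking all such $Y^\nu$ as open charts makes ${\cal G}$ a normal complex space, with uncountably many components. It is Hausdorff because two germs at the same point lie in a common chart. Each $Y^\nu$ is proper over $O$, and hence closed in $\pi^{-1}(O)$.

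Sending $x$ to the image under $\Phi$ of the germ $(M,x)$ defines a locally biholomorphic map
$$
F:\Eb\setminus V\longrightarrow{\cal G},\qquad \pi\circ F=\Phi .
$$
Let $X$ be the closure of its image, and put $X^\circ=X\setminus F(\partial E)$. By Lemma 3.2,
\begin{equation}\label{two}
X=Y_0^\nu\ \hbox{ over }\PP^N\setminus\Gamma_0,\qquad\quad
X=Y_1^\nu\cup F({\cal K})\ \hbox{ over }\PP^N\setminus\Gamma_1 .
\end{equation}
As $\Gamma_0\cap\Gamma_1=\emptyset$, it follows that $X$ is compact. A point of $X^\circ$ over $\Gamma_0$ does not lie in $F({\cal K})$, since $\Phi$ is injective on ${\cal K}$. Hence every point of $X^\circ$ has a neighborhood which, for $j=0$ or $j=1$, is open in $Y_j^\nu$ and has its $F$--preimage in $E_j$. In particular $X^\circ$ is open in ${\cal G}$, and the cardinality of the fibers of $F$ agrees almost everywhere on $X^\circ$ with a locally constant positive integer $\mu$.

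Near $F(\partial E)$ the space ${\cal G}$ is smooth and $F(\partial E)$ is a smooth real hypersurface. Also $X^\circ$ is open and closed in ${\cal G}\setminus F(\partial E)$. So every point of $X$ has a neighborhood meeting at most two components of $X^\circ$, and $X^\circ$ has finitely many components.

The next lemma takes the place of Siegel's theorem.

\head{Lemma 3.3}Let $\Sigma'$ be another admissible system, with map $\Phi'$ to $\PP^{N'}$. The closure $\widehat X$ of the image of $(F,\Phi')$ in $X^\circ\times\PP^{N'}$ is analytic of pure dimension $n$, and each of its components is generically finite over $X^\circ$. For almost every $z\in X^\circ$, the fiber of $\widehat X$ over $z$ is $\Phi'(F^{-1}(z))$.

\head{Proof.}We may work over $Y_j^\nu$ and replace $E$ by $E_j$. The products of the members of $\Sigma$ with those of $\Sigma'$ form an admissible system, whose map is $(\Phi,\Phi')$ followed by the Segre embedding. By Lemma 3.2, the closure $Y_j'$ of the image of $(\Phi,\Phi')$ in $(\PP^N\setminus\Gamma_j)\times\PP^{N'}$ is analytic of pure dimension $n$, and the image has full measure in it. Since $\Phi$ is immersive off $V$, each component of $Y'_j$ is generically finite over $Y_j$. Now take the inverse image of $Y'_j$ in $Y_j^\nu\times\PP^{N'}$. The set $\widehat X$ is the union of those of its components which do not lie over the singular set of $Y_j$, and the assertions follow.\done

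Call an admissible system {\it good} if $F$ is injective.

\head{Lemma 3.4}Good systems exist, and the join of a good system with any system is good.

\head{Proof.}Start with an admissible $\Sigma$. In each component of $X^\circ$ choose a point with exactly $\mu$ preimages, and let $\Sigma'$ be an admissible system separating all these finitely many preimages. Near each chosen point $\widehat X$ has at least $\mu$ sheets. The generic number of sheets of the proper map $\widehat X\to X^\circ$ is constant on each component of $X^\circ$. By Lemma 3.3, $\Phi'$ is therefore injective on almost every fiber of $F$.

Suppose that two distinct points $x,y$ define the same germ for $\Sigma\vee\Sigma'$. They do not both lie in ${\cal K}$, so we may assume $y\in E_1$. There is then a local biholomorphism $\phi$ with $\phi(x)=y$ which preserves the map of the join, and hence preserves $\Phi$ and $\Phi'$. On a nonempty open subset of $E\setminus V$ it has no fixed point and preserves both $F$ and $\Phi'$. This is a contradiction, so $\Sigma\vee\Sigma'$ is good. If $F$ is injective to begin with, the same argument applies to the join with any system.\done

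\head{Proposition 3.5}Let $\Sigma$ be good. Then $X$ is a compact normal complex space with smooth boundary $F(\partial E)$, and $F$ identifies $\Eb\setminus V$ with an open set $U\subset X$ whose complement has measure zero. Every $s\in{\cal R}_l$, $l\geq1$, extends to a meromorphic pluricanonical form on $X$.

\head{Proof.}If the open set $Y_1^\nu$ met $F(\partial E)$, some point would have preimages in both ${\cal K}$ and $E_1$. So by (\ref{two}), $X$ coincides with $F({\cal K})$ near $F(\partial E)$. The first assertion now follows from Lemma 3.2.

Since $\mu=1$, the set $\widehat X$ of Lemma 3.3 is the graph of a meromorphic map. Taking $\Sigma'=\Sigma\vee(s,t)$, we see that every quotient $s/t$ of two elements of the same ${\cal R}_l$ is meromorphic on $X$. Renumber $\Sigma$ so that the meromorphic $n$--form $\eta=d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)$ is not zero. Then $W=s_0^{n+1}\eta\in{\cal R}_{m'}$. For $s\in{\cal R}_l$, the function $s/\eta^l=s\,s_0^{(n+1)l}/W^l$ is a quotient of two elements of ${\cal R}_{lm'}$, so it is meromorphic.\done

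\sect{4}{Schwarz lemma and analyticity of the added set}

Fix a good system $\Sigma\subset{\cal R}_m$. By Hironaka's theorem there is a compact manifold with boundary $Z$, obtained from $X$ by blow--ups with centers disjoint from $U$, with the following property. There is a compact divisor $D_0=\sum D_j$ with simple normal crossings, disjoint from $U$ and containing the exceptional divisors, outside which $\pi:Z\to\PP^N$ is an immersion and the forms $s_i$ are holomorphic without common zeros. We write $\beta=\pi^*\omega_{FS}$ on $Z$ as well. The volume form $\Psi=\rho^{1/m}\omega^n$ does not depend on $\omega$. It is smooth and positive on $Z\setminus D_0$, where $dd^c\log\Psi=\beta/m$. Since $\Psi$ is integrable, the $s_i$ have poles of order at most $m-1$.

Let $\sigma_j$ be the section defining $D_j$. There are Hermitian metrics with $|\sigma_j|^2<e^{-1}$, a smooth function $f$ and small numbers $\delta_j>0$ such that
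$$
\omega_Z=\frac\beta m+dd^c\Big(f+\sum\delta_j\log|\sigma_j|^2\Big)
$$
extends from $Z\setminus D_0$ to a K\"ahler form on $Z$. To see this, cover $X$ by finitely many open subsets $X_i$ of ${\cal G}$, each finite and proper over a ball in $\PP^N$ and carrying a smooth strictly plurisubharmonic function $g_i$. Let $\eta_i$ be compactly supported functions on the $X_i$, pulled back from the balls, with no common zero on $X$. By the Cauchy--Schwarz inequality, $dd^c(\eta_i^2g_i)\geq\frac12\eta_i^2dd^cg_i-C\beta$. So $\beta/m+dd^cf$ is K\"ahler on $X$ when $f$ is a small multiple of $\sum\eta_i^2g_i$. The blow--ups are handled as usual by subtracting a small exceptional divisor. Positivity being an open condition, all the $\delta_j$ can then be made positive.

For small $\delta>0$ put
$$
\widetilde\Psi=\Psi\,e^f\prod_j|\sigma_j|^{2\delta_j}(-\log|\sigma_j|^2)^{-\delta},\qquad
\omega_P=dd^c\log\widetilde\Psi .
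$$
Then $\omega_P=\omega_Z-\delta\sum dd^c\log(-\log|\sigma_j|^2)$ is a K\"ahler metric of Poincar\'e type on $Z\setminus D_0$. It has bounded curvature, it satisfies $\omega_P\geq c\,\omega_Z$, and $\omega_P^n$ is comparable to $\omega_Z^n/\prod|\sigma_j|^2(\log|\sigma_j|^2)^2$ (see \cite{Ko}). Writing $|\sigma|=\prod|\sigma_j|$, we have for some $\varepsilon,q>0$
\begin{equation}\label{comp}
\widetilde\Psi\leq C\omega_P^n,\qquad \widetilde\Psi\leq C|\sigma|^{\varepsilon}\Psi,\qquad \omega_P\leq C|\sigma|^{-q}\beta .
\end{equation}
The first inequality comes from the bound on the poles of the $s_i$. The last comes from the Nullstellensatz, since the maximal minors of $d\pi$ have common zeros only on $D_0$.

On $U=\Eb\setminus V$ define
$$
w=\log\frac{\widetilde\Psi}{\omega^n},\qquad \tau={\rm tr}_\omega\,\omega_P,\qquad\hbox{so that}\quad dd^cw=\omega_P-\theta .
$$
By (\ref{comp}) and (\ref{wr}),
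$$
e^w\leq C|\sigma|^\varepsilon\rho^{1/m},\qquad
e^w\leq C|\sigma|^{-nq}\rho^{-n-1}{\cal W},\qquad
\tau\leq C|\sigma|^{-q}\rho^{-1}\sum|\nabla s_i|^2 .
$$
Multiply the last two inequalities by high powers of the first. We find that for all sufficiently large $a$, and every compact $L\subset\Eb$,
\begin{equation}\label{nearV}
(1+\tau)\,e^{aw}\leq C_L\,{\cal W}\qquad\hbox{on }L\setminus V .
\end{equation}
The exponent $a$ does not depend on $L$. In particular $w$ tends to $-\infty$ along $V$.

We now prove a weighted form of Yau's Schwarz lemma \cite{Y2}.

\head{Proposition 4.1}There are constants $C$ and $Q$ such that $w\leq C$ and $\omega\leq Ce^{-Qw}\omega_P$ on $U$.

\head{Proof.}Let $\Delta={\rm tr}_\omega dd^c$. The Chern--Lu inequality gives $\Delta\log\tau\geq-A-C_1\tau$, where $C_1$ bounds the bisectional curvature of $\omega_P$. Also $\Delta w\geq\tau-nA$. Fix $a\geq C_1+1$ as in (\ref{nearV}), and put $H=\log\tau+aw$. Then $\Delta H\geq\tau-C$. By (\ref{comp}) we have $e^w\leq C\tau^n$, so $e^H\leq C\tau^{1+na}$. With $\kappa=1/(1+na)$ this gives
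$$
\Delta H\geq c\,e^{\kappa H}-C\qquad\hbox{on }U .
$$
By (\ref{nearV}), $e^H$ extends continuously by zero across $V$. So $H$ is bounded above within distance $2$ of $\partial E$. Let $x_0\in U$ be any other point and let $r$ be the distance from $x_0$. The function $H+\frac2\kappa\log(1-r^2)$ attains its maximum over $\{r<1\}$ at a point of $U$. At that point the Laplacian comparison theorem, with Calabi's trick at the cut locus, gives
$$
c\,e^{\kappa H}\leq C+C(1-r^2)^{-2}.
$$
Hence $H(x_0)\leq C$ with $C$ independent of $x_0$.

It follows that $e^{(a+1/n)w}\leq Ce^H\leq C$. The eigenvalues of $\omega_P$ with respect to $\omega$ are at most $Ce^{-aw}$, and by (\ref{comp}) their product is at least $ce^w$. So each of them is at least $ce^{Qw}$ for $Q=1+(n-1)a$.\done

Since $w$ is bounded above, we may and do enlarge $Q$ so that $Q\geq a$.

\head{Lemma 4.2}The metric $\widehat\omega=\omega+\omega_P$ has finite volume on $U$, and
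\begin{equation}\label{energy}
\int_{\{w>-j\}}|dw|^2_{\widehat\omega}\,\widehat\omega^n\leq Cj,\qquad j\geq1 .
\end{equation}
There are Lipschitz functions $0\leq\zeta_i\leq1$ with compact support in $U$ such that $\zeta_i\to1$ pointwise and $\int_U|d\zeta_i|^2_{\widehat\omega}\,\widehat\omega^n\to0$.

\head{Proof.}The volume is finite by Proposition 2.2 with $u=w$ and $b=1$. Put $T=\widehat\omega^{n-1}$ and $h=\max(w+j,0)$. Then $h\leq Cj$ and $h$ vanishes near $V$. We multiply the inequality $dd^cw\wedge T\geq-A\omega\wedge T$ by $\chi_R^2h$ and integrate by parts. As in (\ref{stokes}) we get
$$
\frac12\int_U\chi_R^2\,dh\wedge d^ch\wedge T\leq Cj+\int_{\partial E}h\,d^cw\wedge T+\frac{Cj^2}{R^2}.
$$
The boundary term is at most $Cj$, and $R\to\infty$ gives (\ref{energy}). The functions $\zeta_i=\chi_i\cdot\min(1,\max(0,2+w/i))$ then have energy $O(1/i)$.\done

We shall use two facts on Lelong numbers. By Siu \cite{Si}, the set where a closed positive current has Lelong number at least $c>0$ is analytic. By Skoda \cite{Sk}, there is a universal $c_0>0$ such that $e^{-\varphi}$ is integrable near any point where the plurisubharmonic function $\varphi$ has Lelong number less than $c_0$.

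\head{Proposition 4.3}The set $Z\setminus U$ is analytic.

\head{Proof.}We work in the interior of $Z$. Both $\theta$ and $\omega_Z$ are bounded by $C\widehat\omega$ on $U$. So $\theta$ has finite mass, and its extension by zero is a positive current $\widetilde\theta$. For a test form $\eta$ of degree $2n-3$,
$$
\Big|\int_U\zeta_i\,\theta\wedge d\eta\Big|=\Big|\int_Ud\zeta_i\wedge\theta\wedge\eta\Big|\leq C\int_U|d\zeta_i|_{\widehat\omega}\,\widehat\omega^n\longrightarrow0 .
$$
Thus $\widetilde\theta$ is closed, and locally $\widetilde\theta=dd^c\psi$ with $\psi$ plurisubharmonic.

With $\gamma$ as in Section 2, the functions $w_j=\gamma(w+j)-j$ are bounded and decrease to $w$. They have finite energy by (\ref{energy}), and they satisfy $dd^cw_j+\theta\geq0$ on $U$. For a positive test form $\eta$ of bidegree $(n-1,n-1)$, integration by parts gives
$$
0\leq\int_U\zeta_i(dd^cw_j+\theta)\wedge\eta
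\leq\int_U\zeta_i\,(w_j\,dd^c\eta+\theta\wedge\eta)+C\int_U|d\zeta_i|_{\widehat\omega}\big(|w_j|+|dw_j|_{\widehat\omega}\big)\widehat\omega^n .
$$
The last integral tends to zero as $i\to\infty$. Since $Z\setminus U$ has measure zero, $dd^cw_j+\widetilde\theta\geq0$ on $Z$. Hence $w_j+\psi$ agrees almost everywhere with a plurisubharmonic function, and so does the decreasing limit $w+\psi$. Therefore
$$
\Theta=dd^cw+\widetilde\theta
$$
is a closed positive current. On $U$ it equals $\omega_P$, so its Lelong numbers vanish there.

Put $c_1=c_0/((2n+1)Q)$. We claim that $\Theta$ has Lelong number at least $c_1$ at every point $p\in Z\setminus(U\cup D_0)$. Suppose not. As $\psi$ is locally bounded above, Skoda's theorem shows that $e^{-Qw}\in L^{2n+1}$ on a coordinate ball centered at $p$ whose closure misses $D_0$. By H\"older's inequality, $e^{-Qw}|z|^{1-2n}$ is integrable on this ball. So $e^{-Qw}$ is integrable along almost every radius. Choose such a radius containing a point of $U$, and follow it from that point towards $p$ until it first leaves $U$. We obtain a segment $\ell:[0,t_0)\to U$ with
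\begin{equation}\label{seg}
\int_0^{t_0}e^{-Qw(\ell(t))}dt<+\infty ,
\end{equation}
whose end point in $Z$ is not in $U$. On the ball $\omega_P$ is comparable to the Euclidean metric. By Proposition 4.1 and the Cauchy--Schwarz inequality, the $\omega$--length of $\ell|_{[t,t_0)}$ is at most $C(t_0-t)^{1/2}$. Since $\Eb$ is complete, $\ell(t)$ converges in $\Eb$ to a point $x$. This point is not in $U$, so $x\in V$ and all the $W_I$ vanish at $x$. Now (\ref{nearV}) gives
$$
e^{Qw(\ell(t))}\leq C\,{\cal W}(\ell(t))\leq C\,d_\omega(\ell(t),x)^2\leq C(t_0-t),
$$
which contradicts (\ref{seg}).

So $Z\setminus U$ is the union of $D_0$ and the set where the Lelong number of $\Theta$ is at least $c_1$. It is analytic by Siu's theorem.\done

The set $Z\setminus U$ is compact and does not meet the boundary. Further blow--ups turn it into a divisor with simple normal crossings and keep $Z$ K\"ahler. We have thus proved the following.

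\head{Proposition 4.4}For every good system $\Sigma$ there is a biholomorphism $F:\Eb\setminus V(\Sigma)\to Z\setminus D$, with $Z$ and $D$ as in the Main Theorem, and a holomorphic map $\pi:Z\to\PP^N$ with $\pi\circ F=\Phi$. Every $s\in{\cal R}_l$ is meromorphic on $Z$, with poles of order less than $l$ along $D$.\done

\sect{5}{Proof of the Main Theorem}

It remains to shrink $V$ by taking joins. The difficulty is that $V$ might have infinitely many irreducible components. Let $\Sigma$, $Z$ and $D$ be as in Proposition 4.4.

We first record a remark on meromorphic extension. Let $P$ be a complex manifold, let $P'\subset P$ be a nowhere dense analytic set, and let $g:P\setminus P'\to Z\setminus D$ be holomorphic. If $\pi\circ g$ extends meromorphically to $P$, then so does $g$. Indeed, enlarge $Z$ slightly across its boundary, and consider the analytic set of pairs $(x,z)$ such that $(x,\pi(z))$ lies in the graph of the extension of $\pi\circ g$. Since $\pi$ is locally injective on $Z\setminus D$, the graph of $g$ is open and closed in the part of this set over $P\setminus P'$. Its closure is therefore analytic, and it is proper over $P$ because $Z$ is compact.

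In particular $F$ is meromorphic on $E$. Next let $\Sigma'$ be a join of $\Sigma$ with another system, with model $(Z',D')$. Then $D'\cup(V\setminus V(\Sigma'))$ is analytic in $Z'$, because the $W_I$ are meromorphic on $Z'$ with poles only on $D'$. As $\Phi$ is meromorphic on $Z'$, the identity of $\Eb\setminus V$ extends to a bimeromorphic map from $Z'$ to $Z$.

The next proof uses Dickson's lemma: every infinite sequence in ${\bf N}^k$ has two terms $v,v'$ with $v_i\leq v'_i$ for all $i$. Toroidal valuations are controlled in a related way by Hacon, McKernan and Xu \cite{HMX}.

\head{Proposition 5.1}$V$ has only finitely many irreducible components of dimension $n-1$.

\head{Proof.}Let $G$ be such a component. Choose a smooth point $x\in G$ of $V$ near which $F$ is holomorphic, and coordinates $(t,y)$ at $x$ with $G=\{t=0\}$. Since $F$ is a homeomorphism from $\Eb\setminus V$ onto $Z\setminus D$, we have $F(x)\in D$. Let $D_1,\dots,D_k$ be the components of $D$ through $F(x)$. Let $S$ be the stratum of $D$ containing $F(x)$, that is, the connected component through $F(x)$ of the set of points lying on exactly these $k$ components. Choose coordinates $(z_1,\dots,z_k,z')$ at $F(x)$ with $D_i=\{z_i=0\}$. Then
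$$
z_i\circ F=t^{v_i}u_i(t,y),\qquad 1\leq i\leq k,
$$
with integers $v_i\geq1$ and units $u_i$. For $\Omega=dz_1\wedge\dots\wedge dz_k\wedge dz'/(z_1\cdots z_k)$ we have $F^*\Omega=J\,t^{-1}dt\wedge dy$, where $J$ is holomorphic and has no zero off $G$.

By Proposition 4.4 each $s\in{\cal R}_l$ has the form $\varphi\,\Omega^l$, with $\varphi$ holomorphic and vanishing on $D$. Near $x$, therefore,
$$
s=(\varphi\circ F)\,J^l\,t^{-l}(dt\wedge dy)^l .
$$
If $J(x)$ were zero, $J$ would be divisible by $t$ and every such $s$ would vanish at $x$. This contradicts the construction in Lemma 2.1, so $J(x)\neq0$. The map
$$
\Lambda(t,y)=\big(t^{v_1}u_1(0,y),\dots,t^{v_k}u_k(0,y),\,z'(F(0,y))\big)
$$
satisfies $\Lambda^*\Omega=J(0,y)\,t^{-1}dt\wedge dy$, so it is locally biholomorphic for $t\neq0$.

Expand $\varphi=\sum_\alpha c_\alpha(z')z_1^{\alpha_1}\cdots z_k^{\alpha_k}$. Let $v(\varphi)$ be the least value of $\langle v,\alpha\rangle$ with $c_\alpha\not\equiv0$, and let $\varphi_v$ be the sum of the terms attaining it. Then $\varphi\circ F=\varphi_v\circ\Lambda+O(t^{v(\varphi)+1})$, and $\varphi_v\circ\Lambda$ is $t^{v(\varphi)}$ times a function of $y$ that is not identically zero. Hence
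\begin{equation}\label{ord}
0\leq{\rm ord}_G\,s=v(\varphi)-l .
\end{equation}
The inequality $v(\varphi)\geq d$ means that $\varphi$ lies in the ideal generated by the monomials with $\langle v,\alpha\rangle\geq d$. So $v(\varphi)$ does not depend on the adapted coordinates and, by the identity theorem, it is the same at all points of $S$.

Suppose there are infinitely many components $G$. There are only finitely many strata. By Dickson's lemma we find $G\neq G'$, with chosen points $x,x'$, which have the same stratum $S$ and satisfy $v_i\leq v_i'$ for all $i$. By Lemma 2.1 there is a join $\Sigma'\subset{\cal R}_l$ of $\Sigma$ with another system such that $x,x'\notin V(\Sigma')$.

Suppose first that $v\neq v'$. Let $s=\varphi\,\Omega^l$ be a member of $\Sigma'$ which does not vanish identically on $G'$; there is at least one. By (\ref{ord}), $v'(\varphi)=l\leq v(\varphi)$. So every monomial of $\varphi_{v'}$ satisfies
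$$
\langle v,\alpha\rangle=\langle v',\alpha\rangle=l .
$$
In particular $v$ and $v'$ are not proportional. The quotients of the various $\varphi_{v'}$ are thus invariant under the action $z_i\mapsto\lambda_1^{v_i}\lambda_2^{v'_i}z_i$ of $(\CC^*)^2$, whose general orbits have dimension two. They therefore define a map of rank at most $n-2$. But the composition of this map with the map $\Lambda$ of $G'$ is the restriction of $\Phi'$ to $G'$. This is impossible, since $\Phi'$ is an immersion at $x'$.

Suppose next that $v=v'$. Let $Z_v$ be the weighted blow--up of $Z$ with weights $v$, that is, the normalized blow--up of the ideal $\sum_{i\leq k}{\cal O}(-(d/v_i)D_i)$, where $d=v_1\cdots v_k$. Let $D_v$ be its prime divisor over $S$. General points of $D_v$ have as coordinates $z'$ and a basis of the Laurent monomials $z^\alpha$ with $\langle v,\alpha\rangle=0$. Since $\Lambda$ is locally biholomorphic for $t\neq0$, the lift of $F$ maps $G$ to $D_v$ with rank $n-1$. The same holds for $G'$. Now $G$ and $G'$ determine two distinct compact prime divisors of $Z'$, and the bimeromorphic map from $Z'$ to $Z_v$ sends both onto $D_v$. This is impossible too, because $Z_v$ is normal and so the inverse map is holomorphic at a general point of $D_v$.\done

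We can now prove assertion (a). Choose a point on each of the finitely many $(n-1)$--dimensional components of $V$. Join $\Sigma$ with a system which is free of base points and immersive at these points. The resulting system $\Sigma'$ is good by Lemma 3.4, and $B=V(\Sigma')\subset V$ has codimension at least two. Proposition 4.4 applied to $\Sigma'$ gives (a).

For (b) we use a topological argument of Demailly \cite{D2}. The complement $Z\setminus D$ has the homotopy type of a finite complex, so the condition on the Betti numbers is necessary. Assume that it holds. Let $\Sigma$ be a good system for which $V$ is nonempty of dimension $n-k$, with $2\leq k\leq n$. Consider the exact sequence
$$
H^{2k-1}(E\setminus V,\RR)\longrightarrow H^{2k}(E,E\setminus V;\RR)\longrightarrow H^{2k}(E,\RR).
$$
The first space is finite dimensional by Proposition 4.4. The last is finite dimensional by assumption if $k<n$, and is zero if $k=n$ because $E$ is connected and noncompact. By duality the middle space is the top Borel--Moore homology of $V$. This is a product of copies of $\RR$, one for each $(n-k)$--dimensional component of $V$. So there are only finitely many such components, and one more join lowers the dimension of $V$. Starting from (a), we reach $V=\emptyset$ after at most $n-1$ steps. Proposition 4.4 then gives (b), and the Main Theorem is proved.\done

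\head{Proof of the Corollary.}In case (i), $\Omega$ has a unique complete K\"ahler--Einstein metric with $Ric=-\omega$ by \cite{MY}. It descends to $M=\Omega/\Gamma$, and the Main Theorem applies.

In case (ii), let $M$ be the interior of the manifold. Let $\varrho<0$ be a smooth defining function of the boundary which is constant outside a compact set. Weak pseudoconvexity gives
$$
\partial\bar\partial\varrho(\xi,\bar\xi)\geq-C|\xi|\big(|\partial\varrho(\xi)|+|\varrho||\xi|\big)
$$
for all vectors $\xi$ of type $(1,0)$. Hence $-dd^c\log(-\varrho)\geq\frac12\varrho^{-2}d\varrho\wedge d^c\varrho-C\omega$. For large $C'$ the form $C'\omega-dd^c\log(-\varrho)$ is therefore a complete K\"ahler metric on $M$, and the Main Theorem applies again.\done

\end{document}
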